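# New upper bounds on the diameter of lattice polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\delta(d,k)$ be the largest graph diameter of a polytope with vertices in $\{0,\dots,k\}^d$. We prove that $\delta(d,k)\le(9k+2)d/11$, which lowers the leading constant of the Kleinschmidt–Onn bound $kd$. We also prove that $\delta(d,k)\le(k-1)(d-1)+2$ for $k\ge4$ and that $\delta(d,3)\le(9d-2)/4$. Finally, we show that $\delta(d,k)=\Theta(k^{d/(d+1)})$ in every fixed dimension $d\ge2$.

## 1. Introduction

A *lattice $(d,k)$-polytope* is the convex hull of a nonempty subset of $\{0,\dots,k\}^d$. Let $\delta(d,k)$ be the largest diameter of the graph of such a polytope.

### Previous results

Naddef [N] proved that $\delta(d,1)=d$, and Kleinschmidt and Onn [KO] that $\delta(d,k)\le kd$. Del Pia and Michini [DM] obtained the bound $kd-\lceil d/2\rceil$ for $k\ge2$, which is exact for $k=2$. For $k\ge 3$, the best general bounds known to us are those of Deza and Pournin [DP] (see [B2] for a recent account):

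$$\delta(d,k)\le kd-\lceil 2d/3\rceil-(k-2)\quad(k\ge4),\qquad \delta(d,3)\le\lfloor 7d/3\rfloor .$$

They lower the second bound by one when $d\not\equiv2\pmod 3$. The values $\delta(3,4)=7$, $\delta(3,5)=9$ and $\delta(3,6)=\delta(5,3)=10$ were later found with computer assistance [CD, DDGP].

Deza, Manoussakis and Onn [DMO] constructed lattice zonotopes of diameter $\lfloor(k+1)d/2\rfloor$ for $k\le2d-1$. They conjectured that $\delta(d,k)\le\lfloor(k+1)d/2\rfloor$ and that $\delta(d,k)$ is always attained by a zonotope.

For fixed $d\ge2$, Deza, Pournin and Sukegawa [DPS] proved that the largest diameter of a lattice zonotope in $[0,k]^d$ is asymptotic to a positive constant times $k^{d/(d+1)}$. A matching upper bound on $\delta(d,k)$ is classical for $d=2$ (see [AZ]). For $d\ge3$, the known upper bounds are linear in $k$.

### New results

**Theorem 1.** For all $d,k\ge1$,
$$\delta(d,k)\le\frac{(9k+2)\,d}{11}.$$

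The earlier bounds save at most $2/3$ of a step per dimension over $kd$ as $d$ grows. Theorem 1 saves $2(k-1)/11$. The next theorem is stronger for small $k$.

**Theorem 2.** Let $d\ge2$.

1. If $k\ge4$, then $\delta(d,k)\le(k-1)(d-1)+2$.
2. $\delta(d,3)\le\lfloor(9d-2)/4\rfloor$.
3. If $u$ and $v$ are the unique minimizer and the unique maximizer of a linear functional on a lattice $(d,3)$-polytope, then their distance is at most $2d$.

Part 1 improves the bound of [DP] by $\lfloor d/3\rfloor-1$. Part 2 is strictly smaller than $\lfloor7d/3\rfloor-1$ for all $d\ge15$, and it gives a computer-free proof that $\delta(5,3)=10$. Thus the coefficient of $d$ improves for every $k\ge3$. Part 3 is the conjectured bound for such pairs of vertices, and the zonotopes of [DMO] attain it.

**Theorem 3.** For every $d\ge2$ there is a constant $K_d$ such that $\delta(d,k)\le K_d\,k^{d/(d+1)}$ for all $k\ge1$. Hence, by [DPS], $\delta(d,k)=\Theta(k^{d/(d+1)})$ for fixed $d$.

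So in each fixed dimension, zonotopes are extremal up to a constant factor. The conjecture of [DMO] itself remains open.

### Method and credits

We build paths by moving an objective vector and following its maximizer, as in the shadow vertex rule of Gass and Saaty [GS]. Black [B1] applied this rule to lattice polytopes. Counting the crossings of random segments with a normal fan follows Dadush and Hähnle [DH]. Weighting edges by their lengths goes back to Kelner and Spielman [KS]; see also [BC]. Section 4 extends the inductive scheme of [KO, DM, DP].

The main new tool is Lemma 4. Among other things, it removes the restriction to three coordinates that [DP] identifies as a limitation of that scheme.

## 2. Moving the objective vector

Throughout, $P$ is a lattice $(d,k)$-polytope and $\operatorname{dist}$ is the distance in its graph. For $I\subseteq[d]=\{1,\dots,d\}$, write $x(I)=\sum_{i\in I}x_i$ and let $\mathbf 1_I$ be the indicator vector of $I$. The unit vectors are $\mathbf e_i$, and $\|\cdot\|$ is the Euclidean norm. To *reflect* coordinate $i$ is to replace $x_i$ by $k-x_i$ in points and $c_i$ by $-c_i$ in objective vectors.

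For an edge $f$ of $P$, let $z_f$ be the difference of its endpoints, in either order. Its normal cone $N_f$ is a $(d-1)$-dimensional cone in $z_f^\perp$.

**Generic vectors.** Let $\mathcal H$ be the finite set of hyperplanes $z^\perp$ with $0\ne z\in\{-k,\dots,k\}^d$. A vector $c$ is *generic* if it lies on none of them. A generic $c$ has no zero coordinate and has a unique maximizer $x^c$ on $P$. This maximizer is unchanged by small perturbations and positive scalings of $c$. Every vertex is of the form $x^c$.

If $c$ is generic and $g$ is arbitrary, then $c+Mg$ is generic for large $M$. Its maximizer is the maximizer of $c$ on the face that maximizes $g$.

A vector $w$ is *generic on $I$* if it vanishes outside $I$ and its restriction to $\mathbb R^I$ is generic. In that case, all coordinates in $I$ are constant on the face that maximizes $w$.

**Shadow paths.** A line is *transversal* if it is contained in no member of $\mathcal H$ and none of its points lies on two members. Almost every translate of a line is transversal, and so is almost every line through a generic point.

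Let $c$ move along a transversal line in direction $g$. The face maximizing $c$ is always a vertex or an edge, so the maximizers trace a path in the graph of $P$, the *shadow path*. It traverses an edge $f$ exactly when $c$ crosses $N_f$. At that moment $c\cdot z_f=0$, and $g\cdot x$ strictly increases along the edge.

In particular, if $c$ and $c'=c-t\mathbf 1_S$ are generic and $t\ge0$, then

$$\operatorname{dist}(x^c,x^{c'})\le x^c(S)-x^{c'}(S).\tag{1}$$

Indeed, after a small translation the line is transversal, and each step lowers the integer $x(S)$.

**Lemma 4.** For all generic $c$ and $c'$,
$$\operatorname{dist}(x^c,x^{c'})\le\sum_{i:\,c'_i<c_i}x^c_i+\sum_{i:\,c'_i>c_i}(k-x^c_i).$$

*Proof.* After reflecting coordinates, we may assume that $c'\le c$. We lower all coordinates at the same speed and stop each one when it reaches its target.

Let $t_1<\dots<t_r$ be the distinct positive values of $c_i-c'_i$, and let $t_0=0$. Put $S_j=\{i:c_i-c_i'\ge t_j\}$ for $1\le j\le r$, and $S_{r+1}=\emptyset$. Define
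$$c^0=c,\qquad c^j=c^{j-1}-(t_j-t_{j-1})\mathbf 1_{S_j},$$
so that $c^r=c'$. Adding one small vector to all the $c^j$ makes them generic without changing the first and last maximizers.

Let $y^j$ maximize $c^j$. Since $y^j\ge0$ and $S_{j+1}\subseteq S_j$, inequality (1) gives
$$\operatorname{dist}(y^{j-1},y^j)\le y^{j-1}(S_j)-y^j(S_j)\le y^{j-1}(S_j)-y^j(S_{j+1}).$$
The sum over $j$ telescopes to $x^c(S_1)$. ∎

For an open axis-parallel cube $C$ of side $r$ and an edge $f$, put
$$\nu_f(C)=r^{1-d}\operatorname{vol}_{d-1}(N_f\cap C).$$

**Lemma 5.** For every such cube, $\sum_f\|z_f\|\,\nu_f(C)\le kd$.

*Proof.* Fix $i$, and take a uniformly random line that is parallel to $\mathbf e_i$ and meets $C$. Projecting along $\mathbf e_i$ shows that it meets $N_f\cap C$ with probability $\nu_f(C)\,|z_{f,i}|/\|z_f\|$.

The coordinate $x_i$ increases along the shadow path of this line. Hence the numbers $|z_{f,i}|$ sum to at most $k$ over the edges of the path. Taking expectations gives
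$$\sum_f \frac{z_{f,i}^2}{\|z_f\|}\,\nu_f(C)\le k.$$
Now sum over $i$. ∎

## 3. Proof of Theorem 1

We first bound the length of a random path in the direction $\mathbf 1=(1,\dots,1)$.

**Lemma 6.** Let $\xi$ be uniform in $(0,1)^d$, and put $p=x^{\xi-\mathbf 1}$ and $q=x^\xi$. Then
$$5\,\mathbb E\operatorname{dist}(p,q)\le2\,\mathbb E[\mathbf 1\cdot(q-p)]+(k+2)d .$$

*Proof.* Almost surely, the segment from $\xi-\mathbf 1$ to $\xi$ defines a shadow path from $p$ to $q$. Put
$$C_t=(0,1)^d-t\mathbf 1,\qquad m_f=|\mathbf 1\cdot z_f|,\qquad \mu_f=\frac1{\|z_f\|}\int_0^1\nu_f(C_t)\,dt .$$

The path uses $f$ exactly when $\xi=y+t\mathbf 1$ for some $t\in[0,1]$ and $y\in N_f\cap C_t$. The linear map $(y,t)\mapsto y+t\mathbf 1$ on $z_f^\perp\times\mathbb R$ has Jacobian $m_f/\|z_f\|$. Hence the path uses $f$ with probability $m_f\mu_f$, and
$$\mathbb E\operatorname{dist}(p,q)\le\sum_f m_f\mu_f.$$

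Let $\chi_f=1$ if $\|z_f\|=1$, and $\chi_f=0$ otherwise. We have
$$\sum_f m_f^2\mu_f=\mathbb E[\mathbf 1\cdot(q-p)],\qquad \sum_f\|z_f\|^2\mu_f\le kd,\qquad \sum_f\chi_f\mu_f\le d .$$
The equality holds because traversing $f$ increases $\mathbf 1\cdot x$ by $m_f$. The first inequality is Lemma 5 integrated over $t$. The last sum is the expected number of edges of length one on the path. There are at most $d$ of these, because the segment crosses each coordinate hyperplane once.

It remains to check that
$$5m_f\le2m_f^2+\|z_f\|^2+2\chi_f .$$

- If $m_f=0$, this is trivial.
- If $m_f=1$, then $\|z_f\|^2$ is odd, so $\|z_f\|^2+2\chi_f\ge3$.
- If $m_f\ge2$, then $2m_f^2\ge4m_f$, and $\|z_f\|^2\ge m_f$ because $z_f$ is integral.

Multiplying by $\mu_f$ and summing over $f$ proves the lemma. ∎

*Proof of Theorem 1.* Let $u=x^a$ and $v=x^b$ be vertices at distance $D$. After reflecting coordinates, assume that $b_i>0$ for all $i$. Put
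$$O=\{i:a_i<0\},\qquad B=\{i:a_i>0\},\qquad n=|O|,\qquad A=u(O)+kn-v(O).$$
We prove two bounds on $D$, one decreasing and one increasing in $A$. Below, $M$ is a sufficiently large number.

**First bound.** Apply Lemma 4 to the ordered pairs $(a,Mb)$, $(Mb,a)$, $(Ma,b)$ and $(b,Ma)$. This gives, respectively,
$$\begin{aligned}
D&\le kn-u(O)+k|B|-u(B), & D&\le v(O)+v(B),\\
D&\le kn-u(O)+u(B), & D&\le v(O)+k|B|-v(B).
\end{aligned}$$
Half the sum of these inequalities is
$$2D\le k|B|+2kn-A.\tag{2}$$
If $n=0$, then $D\le kd/2$ and we are done. Assume that $n\ge1$.

**Second bound.** Choose $w$ generic on $B$, with all its entries in $B$ of the same sign. If $B=\emptyset$, take $w=0$. Put $r_u=u(B)$ if that sign is negative, and $r_u=k|B|-u(B)$ if it is positive. Define $r_v$ in the same way. We choose the sign so that $r_u+r_v\le k|B|$.

Let $G$ be the face maximizing $w$. The coordinates in $B$ are constant on $G$, so we regard $G$ as a lattice $(n,k)$-polytope in $\mathbb R^O$. Let $\xi$ be uniform in $(0,1)^O$. Let $p$ and $q$ be the maximizers on $G$ of $\xi-\mathbf 1_O$ and $\xi$, respectively. We claim that, almost surely,
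$$\operatorname{dist}(u,p)\le r_u+\min\{u(O),\,p(O)\}.\tag{3}$$

First, $p$ maximizes $M^2w+M(\xi-\mathbf 1_O)$ on $P$. Lemma 4, applied from $a$ to this vector, gives $\operatorname{dist}(u,p)\le r_u+u(O)$.

Second, Lemma 4 shows that $u'=x^{a+Mw}$ is within distance $r_u$ of $u$. The vertex $u'$ maximizes the restriction $a_O$ on $G$, and all entries of $a_O$ are negative. Lemma 4, applied in $G$ from $\xi-\mathbf 1_O$ to $Ma_O$, gives $\operatorname{dist}(p,u')\le p(O)$. This proves (3).

The same two arguments, with the positive vectors $\xi$ and $b_O$, give
$$\operatorname{dist}(v,q)\le r_v+\min\{kn-v(O),\,kn-q(O)\}.\tag{4}$$

Use $5\min\{s,t\}\le3s+2t$ in (3) and (4). By the triangle inequality,
$$5D\le5k|B|+3A+2kn-2\bigl(q(O)-p(O)\bigr)+5\operatorname{dist}(p,q).$$
Take expectations and apply Lemma 6 to $G$. The terms involving $q(O)-p(O)$ cancel, leaving
$$5D\le5k|B|+3A+(3k+2)n.\tag{5}$$

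Adding three times (2) to (5) gives
$$11D\le8k|B|+(9k+2)n\le(9k+2)d.\qquad∎$$

## 4. Proof of Theorem 2

Let $k\ge3$. Fix generic vectors $a$ and $b$, and put $u=x^a$ and $v=x^b$. We look for a set of coordinates that can be made constant at a cost of about $k-1$ steps each.

Write $c\sim_Ic'$ if $c$ and $c'$ are generic and have the same signs outside $I$. For nonempty $I$, let $\rho(I)$ be the minimum of
$$\operatorname{dist}(u,x^{a'})+\operatorname{dist}(v,x^{b'})$$
over all $a'\sim_Ia$ and $b'\sim_Ib$ such that $x^{a'}$ and $x^{b'}$ lie in a common face on which every coordinate in $I$ is constant. Such a face is a lattice $(d-|I|,k)$-polytope. Hence, with $\delta(0,k)=0$,
$$\operatorname{dist}(u,v)\le\rho(I)+\delta(d-|I|,k).\tag{6}$$
Reflections do not change $\rho$. We call a nonempty set $I$ *cheap* if $\rho(I)\le(k-1)|I|$.

For $a'\sim_Ia$ and $b'\sim_Ib$, write $u'=x^{a'}$ and $v'=x^{b'}$, and put
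$$\kappa(I,a',b')=\operatorname{dist}(u,u')+\operatorname{dist}(v,v')+u'(I)+v'(I).$$
The next lemma extends Lemma 2.3 of the first arXiv version of [DP] from $|I|\le3$ to all $I$.

**Lemma 7.** We have $\rho(I)\le\kappa(I,a',b')$. The inequality is strict unless some vertex of $P$ vanishes on $I$.

*Proof.* Let $F$ be the face minimizing $x(I)$, and let $y$ maximize $a'$ on $F$. Fix $j\in I$. Let $w$ be generic on $I\setminus\{j\}$, with negative entries there, and let $G$ be the face of $F$ that maximizes $w$. On $G$, the coordinates in $I\setminus\{j\}$ and the sum $x(I)$ are constant, so $x_j$ is constant too.

For large $M$, move the objective vector as follows:
$$a'\ \longrightarrow\ a'-M^2\mathbf 1_I\ \longrightarrow\ a'-M^2\mathbf 1_I+Mw .$$
The three maximizers are $u'$, $y$ and a vertex of $G$. By (1) and Lemma 4, the total distance is at most
$$u'(I)-y(I)+y(I\setminus\{j\})=u'(I)-y_j.$$
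In the same way, $v'$ reaches $G$ in at most $v'(I)$ steps. The objective vectors do not change outside $I$, so $\rho(I)\le\kappa(I,a',b')-y_j$.

If no vertex vanishes on $I$, we can choose $j$ with $y_j>0$. ∎

An *$I$-escape* from a generic vector $c$ is a vector $c'\sim_Ic$ such that
$$\operatorname{dist}(x^c,x^{c'})\le x^c(I)-x^{c'}(I)\tag{7}$$
and such that either (7) is strict or $x^{c'}$ differs from $x^c$ outside $I$. We call $c$ *$I$-rigid* if it has no $I$-escape. Rigidity depends only on $x^c$ and the signs of $c$.

**Lemma 8.** Suppose that some vertex vanishes on $I$ and that $c$ is $I$-rigid. Then for each $i\in I$, either $x^c_i=0$, or $x^c_i=1$ and $c_i>0$.

*Proof.* Put $x=x^c$ and $S=\{i\in I:x_i>0\}$. We use induction on $x(I)$, and we may assume that $S\neq\emptyset$.

Let $g=\mathbf 1_S+kd\,\mathbf 1_{I\setminus S}$, and perturb $c$ so that the line $c-tg$ is transversal. The minimum of $g$ on $P$ is $0$, while $g\cdot x>0$. So the shadow path leaves $x$ at some time $t_0>0$. It moves to a neighbor $x'=x^{c'}$, where $c'=c-tg$ and $t$ is slightly larger than $t_0$.

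Since $g\cdot x'<g\cdot x=x(S)\le kd$, the vertex $x'$ vanishes on $I\setminus S$, and $x'(I)<x(I)$. So (7) holds. By rigidity, $x'(I)=x(I)-1$, and $x'$ agrees with $x$ outside $I$.

It follows from the triangle inequality that an $I$-escape from $c'$ would be an $I$-escape from $c$. Thus $c'$ is $I$-rigid, and the induction hypothesis applies to it. In particular, $x'_i\le1\le x_i$ for all $i\in S$. Therefore $x'=x-\mathbf e_j$ for some $j\in S$.

This edge is orthogonal to $c-t_0g$, so $c_j=t_0>0>c'_j$. By induction $x'_j=0$, and so $x_j=1$. For $i\in S\setminus\{j\}$ we have $x_i'=x_i>0$, so induction gives $x_i=1$ and $c_i>c'_i>0$. ∎

A *state* is a triple $(I,a',b')$ with $I\ne\emptyset$, $a'\sim_Ia$ and $b'\sim_Ib$, such that
$$\kappa(I,a',b')\le(k-1)|I|+1\qquad\text{and}\qquad u'_i+v'_i=k\ \text{ for all }i\notin I .$$
The next lemma shows that an escape enlarges a state. It also holds with the roles of $a'$ and $b'$ exchanged.

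**Lemma 9.** Let $(I,a',b')$ be a state in which $I$ is not cheap. Then some vertex vanishes on $I$.

Suppose also that $a''$ is an $I$-escape from $a'$. Put $u''=x^{a''}$ and $T=\{i\notin I:u''_i\ne u'_i\}$. Then $\operatorname{dist}(u',u'')=u'(I)-u''(I)$ and $T\neq\emptyset$. Moreover, after reflecting some coordinates in $T$:

- (a) $\rho(J)\le(k-1)|J|+1$ whenever $I\subseteq J\subseteq I\cup T$;
- (b) $(I\cup T,a'',b')$ is a state;
- (c) if $I\cup T$ is not cheap, then $u''_i+v'_i=k-1$ for all $i\in T$.

*Proof.* The first assertion follows from the strict case of Lemma 7. By Lemma 7, inequality (7) and the triangle inequality,
$$(k-1)|I|+1\le\rho(I)\le\kappa(I,a'',b')\le\kappa(I,a',b')\le(k-1)|I|+1 .$$
So (7) is an equality for this escape, and hence $T\ne\emptyset$.

For $i\in T$ we have $u''_i+v'_i\ne k$. After reflecting coordinate $i$ if necessary, $u''_i+v'_i\le k-1$. For $I\subseteq J\subseteq I\cup T$ we therefore have
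$$\rho(J)\le\kappa(J,a'',b')=(k-1)|I|+1+\sum_{i\in J\setminus I}(u''_i+v'_i)\le(k-1)|J|+1 .$$
Statements (a), (b) and (c) follow. ∎

Call a generic vector $c$ *normalized* if $c_i<0$ whenever $x^c_i=0$, and $c_i>0$ whenever $x_i^c=k$. This property is invariant under reflections. Every vertex maximizes a normalized vector: add large multiples of $-\mathbf e_i$ or $\mathbf e_i$, respectively, for these coordinates.

**Proposition 10.** Let $1\le m\le d$, and assume one of the following:

- (i) $k\ge4$;
- (ii) $k=3$ and $a_ib_i<0$ for all $i$;
- (iii) $k=3$, $m\le4$, and $a$ and $b$ are normalized.

Then there is a cheap set of size less than $m$, or there is a set $J$ of size $m$ with $\rho(J)\le(k-1)m+1$.

*Proof.* By Lemma 7 and a reflection,
$$\rho(\{i\})\le\min\{u_i+v_i,\ 2k-u_i-v_i\}\le k.$$
This settles the case $m=1$.

Let $m\ge2$, and suppose that no set of size less than $m$ is cheap. Then $u_i+v_i=k$ for all $i$, so each $(\{i\},a,b)$ is a state. By Lemma 9(a), it suffices to apply Lemma 9 repeatedly until the set has at least $m$ elements. Lemma 8 is available in every state with $|I|<m$, by the first assertion of Lemma 9.

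(i) Start from $(\{1\},a,b)$. Every state with $|I|<m$ that we reach has a coordinate $i\in I$ with $u'_i+v'_i\ge3$. Initially this is coordinate $1$. Later it is any coordinate just added, by Lemma 9(c). So $u'_i\ge2$ or $v_i'\ge2$. By Lemma 8, one of $a'$ and $b'$ has an $I$-escape, and we can continue.

(ii) Start in the same way. The first step is possible because $u_1+v_1=3$. In a later state with $|I|<m$, let $i$ be a coordinate just added. Then $u'_i+v'_i=2$. Also $a'_ib'_i<0$, because all escapes so far preserved the signs in coordinate $i$. If both $a'$ and $b'$ were $I$-rigid, Lemma 8 would give $u'_i=v'_i=1$ and $a'_i,b'_i>0$, a contradiction. So we can continue.

(iii) By case (ii), we may assume that $a$ and $b$ have the same sign in some coordinate. After relabeling and reflecting, $a_1<0$ and $b_1<0$. By normalization, neither $u_1$ nor $v_1$ equals $3$. By symmetry, assume that $u_1=2$ and $v_1=1$.

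Starting from $(\{1\},a,b)$, we make the following three enlargements, stopping early if the size reaches $m$.

1. Perturb $a$ and follow $a-t\mathbf e_1$ for $t\ge0$ until just after the maximizer first changes. It does change, because $v_1<u_1$. We obtain $a'$ with $a_1'<0$ such that $u'$ is adjacent to $u$ and $u_1'<u_1$. The edge $uu'$ is not parallel to $\mathbf e_1$, because the first coordinate of the objective vector never vanished. So $a'$ is a $\{1\}$-escape. Lemma 9 gives $u'_1=1$ and a state $(I,a',b)$ with $|I|\ge2$.
2. Since $v_1=1$ and $b_1<0$, Lemma 8 gives an $I$-escape $b'$ from $b$. We obtain a state $(I',a',b')$ with $|I'|\ge3$.
3. Since $u'_1=1$ and $a'_1<0$, Lemma 8 gives an $I'$-escape from $a'$. The resulting set has at least four elements. ∎

*Proof of Theorem 2.* We first prove that
$$\operatorname{dist}(u,v)\le(k-1)(d-1)+2\tag{8}$$
in each of three settings:

- $k\ge4$;
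- $k=3$ and $a_ib_i<0$ for all $i$;
- $k=3$ and $d\le5$. Here we choose $a$ and $b$ normalized.

We use induction on $d$. The case $d=1$ is trivial. For $d\ge2$, apply Proposition 10 with $m=d-1$. If it gives a set $J$, then (8) follows from (6) and $\delta(1,k)=1$.

Otherwise it gives a cheap set $I$. In at most $(k-1)|I|$ steps in total, $u$ and $v$ reach vertices $x^{a'}$ and $x^{b'}$ of a face that is a lattice $(d-|I|,k)$-polytope. On that face, these vertices maximize the restrictions of $a'$ and $b'$ to $[d]\setminus I$. The restrictions have the same signs as those of $a$ and $b$, so we remain in the same setting. Induction gives (8).

The first setting is part 1. The second gives part 3, since after perturbing the functional we can take $b=-a$. The third gives part 2 for $2\le d\le5$, where $\lfloor(9d-2)/4\rfloor=2d$.

For $d\ge6$, Proposition 10(iii) with $m=4$, together with (6), gives
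$$\delta(d,3)\le\max\Bigl\{\max_{1\le j\le3}\bigl(\delta(d-j,3)+2j\bigr),\ \delta(d-4,3)+9\Bigr\}.$$
By induction, the right-hand side is at most $(9d-2)/4$. This proves part 2. ∎

## 5. Proof of Theorem 3

Fix $d\ge2$. All implied constants depend only on $d$. Let $\xi$ be uniform in $(0,1)^d$. We show that every vertex $u$ of $P$ satisfies
$$\mathbb E\operatorname{dist}(u,x^\xi)=O(k^{d/(d+1)}).\tag{9}$$
The theorem then follows by taking expectations in $\operatorname{dist}(u,v)\le\operatorname{dist}(u,x^\xi)+\operatorname{dist}(v,x^\xi)$. We may assume that $P$ has at least two vertices.

**Step 1: a starting vector.** Consider the inequalities $(u-y)\cdot a\ge1$, where $y$ ranges over the other vertices of $P$. This system is feasible, and its coefficients are integers of absolute value at most $k$. It has a solution whose nonzero entries are determined by a nonsingular square subsystem of equalities. By Cramer's rule, that solution satisfies $\|a\|_\infty\le d!\,k^d$.

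After perturbing and rescaling it, we obtain a generic $a$ with
$$\|a\|_\infty=1,\qquad (u-y)\cdot a\ge\frac1{2\,d!\,k^d}\quad\text{for all vertices }y\ne u .$$

Put $c(t)=a+t(\xi-a)$ for $0\le t\le1$, and let $\varepsilon=1/(5d\cdot d!\,k^{d+1})$. Since $|(u-y)\cdot(\xi-a)|\le2dk$, the vertex $u$ is the unique maximizer of $c(t)$ for $t\le\varepsilon$. Almost surely, $c(t)$ defines a shadow path from $u$ to $x^\xi$.

**Step 2: the expected number of crossings.** Let $C_t=(1-t)a+(0,t)^d$. The path uses an edge $f$ only if
$$\xi=a+(y-a)/t\quad\text{for some }t\in[\varepsilon,1]\text{ and }y\in N_f\cap C_t.$$
At such a point, the map $(y,t)\mapsto a+(y-a)/t$ on $z_f^\perp\times(0,1]$ has Jacobian at most
$$t^{-(d-1)}\,\frac{\|y-a\|}{t^2}\le2\sqrt d\;t^{-d},$$
because $\|y-a\|\le2\sqrt d\,t$ on $C_t$. Therefore
$$\mathbb E\operatorname{dist}(u,x^\xi)\le2\sqrt d\int_\varepsilon^1\sum_f\nu_f(C_t)\,\frac{dt}t .\tag{10}$$

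**Step 3: long and short edges.** Fix $t\in[\varepsilon,1]$ and $L\ge1$. By Lemma 5, the edges with $\|z_f\|>L$ contribute at most $kd/L$ to $\sum_f\nu_f(C_t)$.

Suppose instead that $\|z_f\|\le L$ and that $N_f$ contains a point $y\in C_t$. Then
$$|z_f\cdot a|=|z_f\cdot(a-y)|\le2\sqrt d\,tL.$$
Choose $j$ with $|a_j|=1$. Once the other coordinates of $z_f$ are fixed, its $j$th coordinate lies in an interval of length $4\sqrt d\,tL$. So there are at most $(2L+1)^{d-1}(1+4\sqrt d\,tL)$ possible vectors $z_f$.

For each such vector $z$, the normal cones of the edges parallel to $z$ lie in $z^\perp$ and have disjoint relative interiors. Their total contribution is thus at most
$$t^{1-d}\operatorname{vol}_{d-1}(z^\perp\cap C_t)\le\sqrt d.$$
The last inequality follows by projecting along a coordinate $i$ for which $|z_i|$ is largest. Altogether,
$$\sum_f\nu_f(C_t)=O\bigl(k/L+L^{d-1}+tL^d\bigr).$$

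Take $L=\min\{k^{1/d},(k/t)^{1/(d+1)}\}$, which is at least $1$. Then
$$\sum_f\nu_f(C_t)=O\bigl(k^{(d-1)/d}+t^{1/(d+1)}k^{d/(d+1)}\bigr).$$

**Step 4: integration.** Substitute this into (10). Since $\log(1/\varepsilon)=O(\log 2k)$ and $\int_0^1t^{1/(d+1)}\,dt/t=d+1$, we obtain
$$\mathbb E\operatorname{dist}(u,x^\xi)=O\bigl(k^{(d-1)/d}\log 2k+k^{d/(d+1)}\bigr).$$
As $(d-1)/d<d/(d+1)$, this proves (9). ∎
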